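\documentclass[10pt,a4paper]{amsart}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage[margin=24mm]{geometry}
\usepackage{enumitem}
\setenumerate{leftmargin=*,label=\textup{(\alph*)}}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ag}{\widehat{\mathfrak{g}}}
\newcommand{\am}{\widehat{\mathfrak{m}}}
\newcommand{\cre}{\mathrm{cr}}
\newcommand{\ann}{\mathrm{an}}
\newcommand{\VV}{\mathsf{V}^k}
\newcommand{\LL}{\mathsf{L}_k}
\newcommand{\WU}{\mathsf{W}^k}
\newcommand{\WS}{\mathsf{W}_k}
\newcommand{\WB}{\overline{\mathsf{W}}_k}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
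\newcommand{\sI}{\mathsf{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathscr{O}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mthm}{Main Theorem}
\newtheorem{assumption}{Assumption}

\begin{document}

\title{Admissible-level W-algebras are rational in category $\cO$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an admissible level for a simple Lie algebra $\g$ and let $f$ be any nilpotent element for which the quantum hamiltonian reduction of $\LL(\g)$ is nonzero. We prove that the simple W-algebra $\WS(\g,f)$ is rational in category $\cO$ and that its ordinary modules are completely reducible. Earlier results of this kind require the W-algebra to be $C_2$-cofinite or $f$ to be of standard Levi type. We deduce ours from a stronger statement: Zhu's functor is an equivalence on the category of all positive-energy modules, untwisted or Ramond twisted, although this category is usually not semisimple.
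\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\g$ be a simple Lie algebra and $k$ an admissible level. The simple affine vertex algebra $\LL=\LL(\g)$ is rational only if $k\in\ZZ_{\ge0}$. Adamovi\'c and Milas conjectured that it is always \emph{rational in category $\cO$}, meaning that its modules in this category are completely reducible and have finitely many simple constituents up to isomorphism \cite{AM}. Arakawa proved this in \cite{Ara16}.

Quantum hamiltonian reduction attaches to each nilpotent $f\in\g$ a universal W-algebra $\WU=\WU(\g,f)$, with simple quotient $\WS$ \cite{KRW}. The reduction of $\LL$ is a quotient of $\WU$. It is nonzero exactly when $f$ lies in the closure of a certain nilpotent orbit $\mathbb{O}_k$ \cite{Ara15a}. When $f\in\mathbb{O}_k$, it is $C_2$-cofinite, and its rationality was conjectured by Kac--Wakimoto and Arakawa \cite{KW08,Ara15a}. This was proved for principal $f$ in \cite{Ara15b}, for a large class of $f$ in \cite{AvE}, and in general by McRae \cite{McR}, using tensor categories.

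Between $f=0$ and $f\in\mathbb{O}_k$, the W-algebras are not $C_2$-cofinite and the natural question is that of Adamovi\'c and Milas: are they rational in category $\cO$? Fehily, Kawasetsu and Ridout showed that the Bershadsky--Polyakov algebras are \cite{FKR}. Arakawa, van Ekeren and Li recently used a version of this property, called stable rationality, in their work on modular invariance. They treat the $f$ of standard Levi type, that is those which are principal in a Levi subalgebra \cite[Thm.~7.9]{AvEL}. To our knowledge, the question has remained open for general $f$, even for ordinary modules.

We answer it for all $\g$, all admissible $k$ and all $f\in\overline{\mathbb{O}}_k$. The strategy is the one used in \cite{FKR} for $\mathfrak{sl}_3$, which has two steps. The first uses the singular vector generating the maximal ideal to show that reduction detects the modules of the simple quotient. The second lifts a would-be extension to the affine algebra, where the linkage principle forbids it. (This second step goes back to \cite{Ara15b}.) The obstacle for general $f$ is that simple W-algebra modules need not be reductions of simple highest-weight modules. We remove it by lifting to affine modules whose top spaces are Whittaker modules, and by proving a linkage principle for these with projective functors.

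\subsection{Results}

Let $\{e,2x,f\}$ be an $\mathfrak{sl}_2$-triple and $\ft$ a Cartan subalgebra of its centraliser. To treat all sectors at once, we fix a real element $s\in\ft$ and grade modules by $L_0-s_0$. The choice $s=0$ gives the untwisted sector, a small generic $s$ gives category $\cO$, and other choices give the Ramond sector. Let $\m\subseteq\g$ be the reductive subalgebra on which $x+s$ has integer eigenvalues, and let $U(\m,f)$ be its finite W-algebra. Throughout this subsection, $k$ is admissible and $f\in\overline{\mathbb{O}}_k$.

The first result identifies the Zhu algebra for this grading.

\begin{mthm}[Theorem \ref{thm:detect} and Corollary \ref{cor:zhu}]\label{m1}
The Zhu algebra of $\WS$ is a finite product $\prod_\lambda A_\lambda$ of quotients of $U(\m,f)$, indexed by the central characters of the highest-weight $\LL$-modules. Each $A_\lambda$ is either finite-dimensional and semisimple or has no nonzero finite-dimensional module.
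\end{mthm}

\noindent In the Ramond sector, this can be extracted from \cite[Thm.~8.1]{Ara15b} and \cite{AvE}. We need it for every $s$ and prove it by extending the argument of \cite[App.~A]{FKR}.

The central result says that nothing happens above the top space.

\begin{mthm}[Theorem \ref{thm:equiv}]\label{m2}
Taking singular vectors is an equivalence from the category of positive-energy $\WS$-modules to the category of graded modules of the Zhu algebra (with the same condition on degrees).
\end{mthm}

\noindent No finiteness or weight condition is imposed on the graded pieces. In particular, a relaxed highest-weight module has the same submodule structure as its top space, and $L_0-s_0$ never has Jordan blocks on a positive-energy module (Corollary \ref{cor:nolog}).

Combining the two theorems answers the question above.

\begin{mthm}[Theorem \ref{thm:rational}]\label{m3}
For every $s$, the $\WS$-modules that are ordinary with respect to $L_0-s_0$ are completely reducible, and there are finitely many simple ones. In particular, $\WS$ is rational in category $\cO$, in the untwisted and Ramond sectors, and its ordinary modules are completely reducible.
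\end{mthm}

\noindent For $f\in\mathbb{O}_k$, we also recover McRae's theorem, without tensor categories. The hypothesis $f\in\overline{\mathbb{O}}_k$ cannot be dropped: the minimal W-algebras of type $D$ at nonnegative integer levels are $C_2$-cofinite but not rational \cite{ACKLS}.

\subsection{Outline}

Section \ref{sec:W} fixes notation and recalls what we need about affine and finite W-algebras. Section \ref{sec:univ} concerns $\WU$ at any noncritical level. There we construct an exact reduction functor and use it to transfer the linkage principle. This functor is modelled on Arakawa's ``$-$'' reduction for good even gradings \cite{Ara11} and on Raskin's affine Skryabin theorem for principal $f$ \cite{Ras}. Section \ref{sec:simple} specialises to admissible levels and proves the main theorems, apart from the singular vector argument, which is in Appendix \ref{app}. Section \ref{sec:ex} gives examples.

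\section{W-algebras and positive-energy modules}\label{sec:W}

\subsection{Quantum hamiltonian reduction}\label{sec:qhr}

Let $k\ne-h^\vee$ and let $\VV$ be the universal affine vertex algebra of $\g$, with invariant form $(\cdot|\cdot)$. Write $\g_j$ for the eigenspaces of $\operatorname{ad}x$. Choose a Cartan subalgebra $\h\supseteq\ft+\CC x$ and root vectors $e_\alpha$ with $[e_\alpha,e_\beta]=N_{\alpha\beta}e_{\alpha+\beta}$.

The ghost algebra $\sG$ is generated by fermions $b_\alpha,c^\alpha$, for $\alpha(x)>0$, and bosons $\Phi_\alpha$, for $\alpha(x)=\frac12$. The singular operator product expansions are
\[
b_\alpha(z)c^\alpha(w)\sim\frac{1}{z-w},\qquad \Phi_\alpha(z)\Phi_\beta(w)\sim\frac{(f|[e_\alpha,e_\beta])}{z-w}.
\]
Set $\Phi_\alpha=0$ if $\alpha(x)\ne\frac12$. The differential $d$ of $\sC=\VV\otimes\sG$ is the residue of the field
\begin{equation}\label{eq:d}
\sum_{\alpha(x)>0}\bigl(e_\alpha+\Phi_\alpha+(f|e_\alpha)\bigr)c^\alpha-\frac12\sum_{\alpha(x),\beta(x)>0}N_{\alpha\beta}\,b_{\alpha+\beta}c^\alpha c^\beta,
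\end{equation}
and $\WU=H^0(\sC)$. The fields $e_\alpha$, $b_\alpha$ and $\Phi_\alpha$ have conformal weight $1-\alpha(x)$ and $\ft$-weight $\alpha$, while $c^\alpha$ has conformal weight $\alpha(x)$ and $\ft$-weight $-\alpha$. The differential preserves both weights. All fields below are chosen homogeneous for both.

We use the following facts from \cite[Secs.~2 and 4]{KW04}. For each $a\in\g$, there is a field $\hat a$, equal to $a$ plus a bilinear expression in the $b_\alpha$ and $c^\alpha$, with these properties.
\begin{itemize}
\item $db_\alpha=\hat e_\alpha+\Phi_\alpha+(f|e_\alpha)$.
\item The $\hat a$ with $a\in\g_{\le0}$, the $c^\alpha$ and the $\Phi_\alpha$ freely generate a $d$-stable subalgebra $\sC^-$. We call them the \emph{standard generators}. They have positive conformal weights, and their operator product expansions are linear in the standard generators and the identity.
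\item Write $\equiv$ for equality modulo derivatives and normally ordered products of standard generators of smaller conformal weight. Then, up to signs,
\[
d\hat a\equiv\sum_\beta([f,a]|e_\beta)\,c^\beta\quad(a\in\g_{\le0}),\qquad d\Phi_\alpha=\sum_\beta(f|[e_\beta,e_\alpha])\,c^\beta.
\]
\item For each $a$ in a basis of the centraliser $\g^f$, there is a closed $W^a\in\sC^-$ with $W^a\equiv\hat a$. These fields freely generate $H^0(\sC^-)=\WU$.
\end{itemize}
Let $X$ run over the $\Phi_\alpha$ and over the $\hat a$, for $a$ in a basis of a complement of $\g^f$ in $\g_{\le0}$. We call the fields $W^a$, $X$ and $dX$ the \emph{adapted generators} of $\sC^-$. The map $\operatorname{ad}f\colon\g_{-j}\to\g_{-j-1}$ is onto for $j\ge0$ and the form $(f|[\cdot,\cdot])$ is nondegenerate on $\g_{1/2}$. So modulo $\equiv$, the adapted generators arise from the standard ones by an invertible linear transformation.

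\subsection{Gradings and Zhu algebras}\label{sec:grad}

Fix $s\in\ft$ with real eigenvalues on $\g$ and put $y=x+s$. If $u$ has conformal weight $\Delta$ and $\ft$-weight $\beta$, we give the mode $u_{(n)}$ the \emph{degree} $\Delta-\beta(s)-n-1$. On $\WU$, this is its eigenvalue under $\operatorname{ad}(L_0-s_0)$. Modes of positive, zero and negative degree are called \emph{creation}, \emph{zero} and \emph{annihilation} modes. The zero mode of $u$, when there is one, is denoted by $o(u)$.

\begin{definition}
A \emph{positive-energy} module is a module $M=\bigoplus_{r\in\RR}M_r$, graded compatibly with the degrees of the modes, such that for each $r$ only finitely many $M_j$ with $j\le r$ are nonzero. Morphisms and submodules are graded. We write $\Sing(M)$ for the space of \emph{singular vectors}, those killed by all annihilation modes, and $M^{\cre}$ for the span of the images of the creation modes.
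\end{definition}

\noindent We often argue by \emph{descending induction on the lowest degree}. A claim about degrees $\le r$ is trivial for modules whose lowest degree exceeds $r$. The induction is finite because the modules that we build from a given one have their degrees in a fixed set with finitely many elements below $r$.

The \emph{Zhu algebra} $\Zhu(\mathsf V)$ of a vertex algebra $\mathsf V$ is the algebra of zero modes, modulo the products that end in an annihilation mode (see \cite[Sec.~3.2]{FKR}). It acts on each $\Sing(M)_r$.

Suppose that $\mathsf V$ is strongly generated by finitely many fields of positive conformal weight. Define the \emph{field weight} of a product of their modes to be the sum of the conformal weights of the generators involved. Commuting two modes produces terms of smaller field weight. Induction on the field weight gives three standard facts.
\begin{enumerate}[label=\textup{(Z\arabic*)}]
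\item A vector is singular if the annihilation modes of the generators kill it.
\item $\Zhu(\mathsf V)$ is spanned by symmetrised monomials in the zero modes of the generators.
\item The module generated by a $\Zhu(\mathsf V)$-submodule $E\subseteq\Sing(M)_r$ is spanned by symmetrised monomials in the creation modes of the generators, applied to $E$.
\end{enumerate}

The degree of $e_\alpha t^n$ is $-n-\alpha(y)$. The affine Kac--Moody algebra therefore decomposes as
\[
\ag=\ag_{\cre}\oplus\am\oplus\ag_{\ann},\qquad\am=\m\oplus\CC K\oplus\CC D_y,\qquad D_y=D+y,
\]
where $\m$ is spanned by the $e_\alpha t^{-\alpha(y)}$ with $\alpha(y)\in\ZZ$ and the $h-(y|h)K$ with $h\in\h$. We identify $\m$ with the subalgebra of $\g$ on which $\operatorname{ad}y$ has integer eigenvalues. It is reductive, it contains $\{e,2x,f\}$, and $\Zhu(\VV)=U(\m)$. On any graded module, $K$ acts as $k$ and $D_y$ acts in degree $r$ as $-r$.

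For an $\m$-module $N$, placed in a single degree, we have the induced and graded coinduced $\ag$-modules
\[
\Ind N\cong U(\ag_{\cre})\otimes N,\qquad\Coind N\cong U(\ag_{\ann})^*\otimes N.
\]
If $M$ has lowest degree $r_0$, there are natural maps $\Ind M_{r_0}\to M\to\Coind M_{r_0}$, bijective in degree $r_0$. We write $L(N)$ for the image of $\Ind N\to\Coind N$.

\subsection{Finite W-algebras}\label{sec:fin}

Let $\n=\m_{>0}$, where subscripts again denote $x$-eigenvalues. Choose a lagrangian $\mathfrak l\subseteq\m_{1/2}$ and set $\fu=\mathfrak l\oplus\m_{\ge1}$. An $\m$-module $N$ is \emph{Whittaker} if $a+(f|a)$ acts locally nilpotently for all $a\in\fu$. The common kernel of these operators is denoted by $\Wh(N)$. Whittaker modules are closed under subquotients and under tensoring with finite-dimensional modules.

\begin{theorem}[{\cite[Appendix]{Pre02}, \cite{GG}}]\label{thm:skr}
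$\Wh$ is an equivalence from Whittaker $\m$-modules to $U(\m,f)$-modules. A Whittaker module $N$ is generated by $\Wh(N)$, and its $\fu$-cohomology, twisted by the character $(f|\cdot)$, vanishes in positive degrees.
\end{theorem}

\noindent We denote the inverse equivalence by $\Sk$. The centre $Z(\m)$ of $U(\m)$ maps isomorphically onto the centre of $U(\m,f)$ \cite{Pre07}, and $\Wh$ respects the two actions.

Let $Q$ be the centraliser of the triple in the adjoint group of $\m$. It acts on $U(\m,f)$ and its identity component preserves every ideal.

\begin{theorem}[{\cite[Thm.~1.2.2]{Los10}, \cite[Thm.~1.2.2]{Los11}}]\label{thm:los}
There are order-preserving maps $J\mapsto J_\dagger$ and $\mathcal I\mapsto\mathcal I^\dagger$ between the ideals of $U(\m)$ and of $U(\m,f)$ with the following properties.
\begin{enumerate}
\item $\Ann(E)^\dagger=\Ann\Sk(E)$, $J\subseteq(J_\dagger)^\dagger$ and $(\mathcal I^\dagger)_\dagger\subseteq\mathcal I$. Hence $J$ kills $\Sk(E)$ if and only if $J_\dagger$ kills $E$.
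\item $\mathcal I\mapsto\mathcal I^\dagger$ preserves intersections and is $Q$-invariant. A $Q$-stable ideal $\mathcal I$ of finite codimension equals $(\mathcal I^\dagger)_\dagger$.
\item For $J$ primitive, $J_\dagger$ is proper and of finite codimension if and only if the associated variety of $J$ is the closure of the orbit of $f$.
\end{enumerate}
\end{theorem}

\section{Modules of the universal W-algebras}\label{sec:univ}

\subsection{Reducing induced and coinduced modules}

The ghost zero modes generate an algebra $\mathsf A$, the tensor product of the Clifford algebra of $\n\oplus\n^*$ and the Weyl algebra of $\m_{1/2}$. Let $\mathcal S$ be the right module of the Weyl algebra generated freely by a vector $1$ killed by $\mathfrak l$. Let $\mathcal F$ be the Fock space of the remaining ghost modes. For a positive-energy $\ag$-module $M$ and an $\m$-module $N$, set
\[
\cC(M)=\bigoplus_r\Hom(\mathcal S,M_r)\otimes\Lambda\n^*\otimes\mathcal F,\qquad \cC_0(N)=\Hom(\mathcal S,N)\otimes\Lambda\n^*.
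\]
Then $\cC(M)$ is a positive-energy $\sC$-module, graded also by ghost number, and $\cC$ is exact. The cohomology $H^\bullet(M)$ of $d$ on $\cC(M)$ is a positive-energy $\WU$-module.

If $N$ is the lowest piece of $M$, then $\cC_0(N)$ is the lowest piece of $\cC(M)$. The fields in each term of \eqref{eq:d} supercommute, so only their zero modes contribute there. Thus $\cC_0(N)$ is the Chevalley--Eilenberg complex of $\n$ acting on $\Hom(\mathcal S,N)$ by $a\mapsto a+\Phi_a+(f|a)$. This $\n$-module is coinduced from the $\fu$-module $N$, twisted by $(f|\cdot)$. Shapiro's lemma and Theorem \ref{thm:skr} give, for Whittaker $N$,
\begin{equation}\label{eq:top}
H^i(\cC_0(N))=0\quad(i\ne0),\qquad H^0(\cC_0(N))\cong\Wh(N),
\end{equation}
where the isomorphism is evaluation at $1\in\mathcal S$. The supercommutator with this differential makes $U(\m)\otimes\mathsf A$ the finite BRST complex, whose cohomology is $U(\m,f)$ \cite[Appendix]{DK}. The isomorphism in \eqref{eq:top} is $U(\m,f)$-linear.

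Let $\cK_{\cre}$ be the tensor product of two free supercommutative algebras. The first is generated by the creation modes of the $b_\alpha$ and $db_\alpha$, and the second by the creation modes of the adapted generators. We turn its elements into operators by symmetrising in each factor. Since $d$ acts linearly on the generators, $\cK_{\cre}$ is a complex and symmetrisation is a chain map. All generators other than the modes of the $W^a$ cancel in pairs. The cohomology of $\cK_{\cre}$ is therefore the polynomial algebra in the creation modes of the $W^a$.

Define $\cK_0$ and $\cK_{\ann}$ in the same way from the zero and annihilation modes, reversing the order of the two factors in $\cK_{\ann}$. The graded pieces of $\cK_{\cre}$ and $\cK_{\ann}$ are finite-dimensional.

\begin{proposition}\label{prop:pbw}
For every $\m$-module $N$, the action of the modes gives isomorphisms of complexes
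\[
\cK_{\cre}\otimes\cC_0(N)\to\cC(\Ind N),\qquad\cC(\Coind N)\to\Hom(\cK_{\ann},\cC_0(N)),\qquad\cK_0\to U(\m)\otimes\mathsf A,
\]
where $\Hom$ is understood in the graded sense.
\end{proposition}

\begin{proof}
These are chain maps, so we need only check that they are bijective.

The module $\cC(\Ind N)$ is freely generated from $\cC_0(N)$ by the creation modes of the currents and ghosts. Filter it by the number of current modes. On the associated graded space, the creation modes of $\hat a$ and $db_\alpha$ act as those of $a$ and $e_\alpha$. Hence $\cC(\Ind N)$ is the tensor product of the first factor of $\cK_{\cre}$ with the subspace $\cC^-$ freely generated from $\cC_0(N)$ by ordered monomials in the creation modes of the standard generators.

The modes of the standard generators span, with the identity, a Lie superalgebra. Let $P$ be its enveloping algebra (with the identity set to $1$) modulo the left ideal generated by the annihilation modes, and let $P_0$ be the algebra generated by the zero modes. Then $\cC^-=P\otimes_{P_0}\cC_0(N)$.

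Filter $P$ by field weight. Then $\gr P$ is the free supercommutative algebra on the creation and zero modes of the standard generators. A mode of a field of conformal weight $\Delta$ raises the filtration by at most $\Delta$. On $\gr P$, annihilation modes and modes of derivatives act as zero. A creation or zero mode of an adapted generator therefore acts on $\gr P$ as multiplication by its linear part plus a polynomial in modes of generators of smaller weight. This change of variables is triangular. It follows that the symmetrised monomials in the adapted creation modes are a basis of $P$ as a right $P_0$-module. This proves the first isomorphism.

The same change of variables shows that the symmetrised monomials in the adapted zero modes are a basis of $P_0$. Filtering $U(\m)\otimes\mathsf A$ by the number of currents then gives the third isomorphism.

Finally, the graded dual of $\cC(\Coind N)$ is the right module freely generated from $\cC_0(N)^*$ by the annihilation modes of the currents and ghosts. The argument above, with all products reversed, identifies it with $\cC_0(N)^*\otimes\cK_{\ann}$. This identification is the transpose of the second map.
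\end{proof}

By the third isomorphism, the symmetrised monomials in the $o(W^a)$ form a basis of $U(\m,f)$. They span $\Zhu(\WU)$, by (Z2). Hence
\begin{equation}\label{eq:zhuuniv}
\Zhu(\WU)\cong U(\m,f).
\end{equation}

\subsection{The reduction functor}

We call a positive-energy $\ag$-module \emph{Whittaker} if its graded pieces are. If $N$ is Whittaker, so are $\Ind N$, $\Coind N$ and their subquotients.

\begin{theorem}\label{thm:red}
Let $M$ be a Whittaker $\ag$-module and $N$ a Whittaker $\m$-module.
\begin{enumerate}
\item $H^i(M)=0$ for $i\ne0$. Thus $H=H^0$ is exact on Whittaker modules.
\item $H(\Ind N)$ is generated by $\Wh(N)$. Every positive-energy $\WU$-module generated by a copy of $\Wh(N)$, consisting of singular vectors of the same degree, is a quotient of $H(\Ind N)$.
\item $\Sing(H(M))=\Wh(\Sing(M))$.
\item Every submodule of $H(M)$ is $H(M')$ for some submodule $M'\subseteq M$.
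\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{prop:pbw}, \eqref{eq:top} and the K\"unneth formula show that (a) holds for $\Ind N$ and $\Coind N$. They also show that:
\begin{itemize}
\item $H(\Ind N)$ is freely generated from $\Wh(N)$ by the symmetrised monomials in the creation modes of the $W^a$;
\item $H(\Coind N)$ has singular vectors only in its lowest degree.
\end{itemize}

(a) Work in a fixed degree and use descending induction on the lowest degree $r_0$ of $M$. The kernel and cokernel of $\Ind M_{r_0}\to M$ have larger lowest degree, so their cohomology is concentrated in ghost number $0$. The long exact sequences give $H^i(M)=0$ for $i>0$. The same argument for $M\to\Coind M_{r_0}$ gives $H^i(M)=0$ for $i<0$.

(b) Let $Y$ be such a module. Consider the submodule of $H(\Ind N)\oplus Y$ generated by the diagonal copy of $\Wh(N)$. By (Z3), it projects isomorphically onto the first summand. It also projects onto the second.

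(c) Let $M^{\ge r}$ be the largest submodule of $M$ supported in degrees $\ge r$. Its piece of degree $r$ is $\Sing(M)_r$. Hence $H(M^{\ge r})_r=\Wh(\Sing(M)_r)$, and this space consists of singular vectors. The $M^{\ge j}$ with $j<r$ give a finite filtration of $M/M^{\ge r}$, whose quotients embed in coinduced modules of lowest degree $j<r$. By (a), $H(M/M^{\ge r})$ has no singular vectors of degree $r$. So every singular vector of $H(M)_r$ lies in $H(M^{\ge r})$.

(d) Let $Y\subseteq H(M)$ have lowest degree $r_0$. By (c) and Theorem \ref{thm:skr}, $Y_{r_0}=\Wh(N')$ for some $N'\subseteq\Sing(M)_{r_0}$. Let $M_1$ be the submodule generated by $N'$. By (a) and (b), $H(M_1)$ is generated by $Y_{r_0}$, so it lies in $Y$. Repeat with $Y/H(M_1)\subseteq H(M/M_1)$. This process stabilises in each degree, and we take $M'$ to be the union of the submodules obtained.
\end{proof}

\subsection{Linkage}\label{sec:link}

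Choose positive roots for $\m$. Together with the roots of $\ag_{\ann}$, they form a positive system for $\ag$ that is conjugate to the standard one under the affine Weyl group. Highest weights, dominance and the shifted Weyl group action will refer to this system. Note that $\alpha(D_y)\ge0$ for all positive $\alpha$.

For a weight $\lambda$ of level $k$ with $\lambda(D_y)\in\RR$, let $\chi_\lambda$ be the corresponding central character of $\am$ and let $\widehat W(\lambda)$ be the integral Weyl group. Define the \emph{linkage class} of $\lambda$ to be
\[
\Lambda(\lambda)=W_\m\,\widehat W(\lambda)\cdot\lambda,
\]
where $W_\m$ is the Weyl group of $\m$. These classes partition the weights, because $\widehat W(w\cdot\mu)=w\widehat W(\mu)w^{-1}$. A graded module over $\m$ or $U(\m,f)$ is \emph{of type} $\Lambda$ if each graded piece is killed by a finite product of ideals $\ker\chi_\mu$ with $\mu\in\Lambda$. This property is inherited by subquotients and extensions.

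Call $\lambda$ \emph{regular dominant} if $\langle\lambda+\rho,\alpha^\vee\rangle\notin\ZZ_{\le0}$ for all positive real roots $\alpha$.

\begin{lemma}\label{lem:dom}
If $\lambda$ and $\mu$ are regular dominant and lie in the same linkage class, then $\lambda(D_y)=\mu(D_y)$.
\end{lemma}

\begin{proof}
Write $\mu=wv\cdot\lambda$ with $w\in W_\m$ and $v\in\widehat W(\lambda)$. Then $\lambda-v\cdot\lambda$ is a sum of positive roots and $w$ fixes $D_y$. Hence $\mu(D_y)\le\lambda(D_y)$. The reverse inequality follows by symmetry.
\end{proof}

The next result extends the affine linkage principle to arbitrary top spaces.

\begin{proposition}\label{prop:link}
If $N$ is of type $\Lambda$ and $M$ is a quotient of $\Ind N$, then $\Sing(M)$ is of type $\Lambda$.
\end{proposition}

\begin{proof}
We use the cohomology $H^\bullet(\ag_{\ann},M)$, computed with the graded dual of $\Lambda^\bullet\ag_{\ann}$. Its zeroth term is $\Sing(M)$. Fix $r$ and call $M$ \emph{good} if this cohomology is of type $\Lambda$ in all degrees $\le r$. If two terms of a short exact sequence are good, so is the third.

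\emph{Step 1: Verma modules with highest weight in $\Lambda$ are good.} By \cite{KK}, the composition factors of such a module have highest weights in $\Lambda$. We show that every $M$ in the affine category $\cO$ with this property is good. Let $r_0$ be its lowest degree. The composition factors of $M_{r_0}$ have highest weights in $\Lambda$. The same is then true of $\Coind M_{r_0}$, which has the same character as $\Ind M_{r_0}$. Moreover, $\Coind M_{r_0}$ is good because its cohomology is $M_{r_0}$. The kernel and cokernel of $M\to\Coind M_{r_0}$ are good by descending induction, so $M$ is good.

\emph{Step 2: $\Ind N$ is good.} By filtering $N$, we may assume that it has central character $\chi_\lambda$ with $\lambda\in\Lambda$. Using $W_\m$, we may take $\lambda$ to be dominant for $\m$. In a fixed degree, the cochain complex of $\Ind N$ has the form $E^\bullet\otimes N$. Here the $E^i$ are finite-dimensional $\am$-modules, almost all zero, and the differentials are natural in $N$. Decompose this complex by generalised central characters and let $\mathcal G^\bullet(N)$ be the summand for those not of the form $\chi_\mu$ with $\mu\in\Lambda$. Then $\mathcal G^\bullet$ is a bounded complex of projective functors on the modules with central character $\chi_\lambda$.

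Let $M_\m(\lambda)$ be the Verma module of $\m$. By Step 1, $\mathcal G^\bullet(M_\m(\lambda))$ is acyclic. Its terms are projective in the category $\cO$ of $\m$, because $\lambda$ is dominant, so it is contractible. By \cite[Thm.~3.5]{BG}, evaluation at $M_\m(\lambda)$ is bijective on natural transformations between such projective functors. The contracting homotopy therefore lifts to $\mathcal G^\bullet$. Hence $\mathcal G^\bullet(N)$ is acyclic for every $N$.

\emph{Step 3: submodules of good modules are good.} Let $M'$ be a submodule of a good module $M$ and use descending induction on its lowest degree $r_0\le r$. As $M'_{r_0}\subseteq\Sing(M)$ is of type $\Lambda$, Step 2 shows that $\Ind M'_{r_0}$ is good. The kernel of $\Ind M'_{r_0}\to M'$ is good by induction, so its image $M''$ is good. Then $M/M''$ is good, and its submodule $M'/M''$ is good by induction. Thus $M'$ is good.

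By Steps 2 and 3, every quotient of $\Ind N$ is good, for every $r$.
\end{proof}

\begin{theorem}\label{thm:link}
Let $Y$ be a positive-energy $\WU$-module generated by a $U(\m,f)$-module $E\subseteq\Sing(Y)_j$ of type $\Lambda$. Then $\Sing(Y)$ is of type $\Lambda$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:red}(a), (b) and (d), $Y\cong H(M)$ for a quotient $M$ of $\Ind\Sk(E)$. Now apply Theorem \ref{thm:red}(c) and Proposition \ref{prop:link}.
\end{proof}

\section{Modules of the simple admissible-level W-algebras}\label{sec:simple}

Let $\sI$ be the maximal ideal of $\VV$ and let $H(\sI)$ be the image of $H^0(\sI\otimes\sG)$ in $\WU$. The quotient $\WB=\WU/H(\sI)$ is the reduction of $\LL$. For admissible $k$, it is nonzero if and only if $f\in\overline{\mathbb{O}}_k$ \cite{Ara15a}.

\begin{assumption}
From here on, $k$ is admissible and $f\in\overline{\mathbb{O}}_k$.
\end{assumption}

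\noindent Then $\WS$ is a quotient of $\WB$. We work with $\WB$ and check after Theorem \ref{thm:equiv} that the two agree.

\subsection{The Zhu algebra}

We collect the facts about $\LL$ that we need.

\begin{theorem}\label{thm:aff}
\leavevmode
\begin{enumerate}
\item \cite[Cor.~1]{KW88} $\sI$ is generated by one singular vector.
\item \cite{Ara16} The highest weights of the simple highest-weight $\LL$-modules are regular dominant. They are finite in number, up to multiples of the imaginary root $\delta$.
\item \cite[Thm.~3.4]{AvE} For the Sugawara grading, the Zhu algebra of $\LL$ is a finite product of primitive quotients of $U(\g)$.
\end{enumerate}
\end{theorem}

\noindent We call the weights in (b) \emph{allowed}. By (b) and (c), $Z(\g)$ acts semisimply on the Zhu algebra, with regular central characters. The Harish-Chandra map is unramified at such characters, so:
\begin{equation}\label{eq:ss}
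\text{in any $\LL$-module, $\h$ acts semisimply on the vectors killed by all positive root vectors.}
\end{equation}
Twisting by the affine Weyl group preserves $\LL$-modules. Hence (b) and \eqref{eq:ss} also hold for the positive system of Section \ref{sec:link}.

Let $F\subset\sI$ be the finite-dimensional $\g$-module generated by the singular vector. It is killed by $t\g[t]$, so
\begin{equation}\label{eq:prim}
[a_{(m)},v_{(n)}]=(av)_{(m+n)},\qquad a\in\g,\ v\in F.
\end{equation}
The zero modes of $F$ therefore span an $\operatorname{ad}\m$-stable subspace $o(F)\subseteq U(\m)$. Let $J$ be the ideal that it generates. By \eqref{eq:prim}, the images of the modes of $F$ span a submodule of $\Ind N$ whose lowest piece is $JN$. Consequently,
\begin{equation}\label{eq:zhuL}
L(N)\ \text{is an $\LL$-module}\iff JN=0.
\end{equation}

For $\lambda$ allowed, let $J_\lambda\subset U(\m)$ be the annihilator of the simple highest-weight module $L_\m(\lambda)$. As $\lambda$ is dominant, $J_\lambda$ is the unique maximal ideal with its central character.

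\begin{proposition}\label{prop:J}
$J$ is the intersection of the finitely many ideals $J_\lambda$ with $\lambda$ allowed.
\end{proposition}

\begin{proof}
Write $U=U(\m)$. By Duflo's theorem \cite{Duf} and \eqref{eq:zhuL}, the primitive ideals containing $J$ are the $J_\lambda$. Their intersection is nilpotent modulo $J$. So for large $n$, $U/J$ is the product of the algebras $U/(J+\fz_\lambda^nU)$, where $\fz_\lambda=J_\lambda\cap Z(\m)$. Fix $\lambda$ and write $\fz=\fz_\lambda$. We must show that the Harish-Chandra bimodule $B=J_\lambda/(J+\fz^nU)$ is zero.

Let $\mathfrak p\subset S(\h)$ be the maximal ideal of $\lambda$ and let $\widetilde M$ be the $\m$-module induced from the module $S(\h)/\mathfrak p^n$ of the Borel subalgebra. As $\lambda$ is regular, $Z(\m)/\fz^n\cong S(\h)/\mathfrak p^n$. Both $U/\fz^nU$ and $\widetilde M$ are free over this ring, and $\widetilde M/\fz\widetilde M=M_\m(\lambda)$. For a Harish-Chandra bimodule $B'$ with $B'\fz=0$, we therefore have
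\[
\Tor_i^{U/\fz^nU}(B',\widetilde M)=\Tor_i^{U/\fz U}(B',M_\m(\lambda)).
\]
On these bimodules, $-\otimes_UM_\m(\lambda)$ is exact and faithful \cite[Thm.~5.9]{BG}. Every $B'$ is a quotient of one that is free on the right, so the groups with $i>0$ vanish. By d\'evissage, $-\otimes_U\widetilde M$ is exact and faithful on the Harish-Chandra bimodules killed on the right by $\fz^n$. In particular, $B\otimes_U\widetilde M$ is the kernel of the surjection $\widetilde M/J\widetilde M\to\widetilde M/J_\lambda\widetilde M$, whose target is nonzero.

It now suffices to show that $\widetilde M/J\widetilde M$ is simple. The highest weights of its composition factors are allowed, hence dominant, so they all equal $\lambda$. Its generalised $\lambda$-weight space is cyclic over $S(\h)$. By \eqref{eq:zhuL} and \eqref{eq:ss}, $\h$ acts semisimply on this space, which is therefore one-dimensional. So the module has length one.
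\end{proof}

The following theorem says that reduction detects the maximal ideal. It plays the role of \cite[Main Thm.~1]{FKR}.

\begin{theorem}\label{thm:detect}
A $U(\m,f)$-module $E$ is killed by the zero modes of $H(\sI)$ if and only if $\Sk(E)$ is killed by $J$.
\end{theorem}

\noindent One direction is quick. If $J$ kills $N=\Sk(E)$, then $\sI\otimes\sG$ acts as zero on $\cC(L(N))$, by \eqref{eq:zhuL}. Hence
\begin{equation}\label{eq:LE}
\mathcal L(E)=H\bigl(L(\Sk E)\bigr)
\end{equation}
is a $\WB$-module with lowest piece $E$. The converse is proved in Appendix \ref{app}.

\begin{corollary}\label{cor:zhu}
Put $A_\lambda=U(\m,f)/(J_\lambda)_\dagger$. Then $\Zhu(\WB)\cong\prod A_\lambda$, with one factor for each of the ideals $J_\lambda$. If the associated variety of $J_\lambda$ is the closure of the orbit of $f$, then $A_\lambda$ is finite-dimensional and semisimple and its simple modules form one $Q$-orbit. Otherwise, $A_\lambda$ has no nonzero finite-dimensional module.
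\end{corollary}

\begin{proof}
The first claim follows from \eqref{eq:zhuuniv}, Proposition \ref{prop:J} and Theorems \ref{thm:detect} and \ref{thm:los}(a). Suppose that $A_\lambda$ has a simple finite-dimensional module, with annihilator $\mathcal P\subset U(\m,f)$. Let $\mathcal I$ be the intersection of the finitely many $Q$-conjugates of $\mathcal P$. Then $\mathcal I^\dagger=\mathcal P^\dagger$ is a proper ideal containing the maximal ideal $J_\lambda$, so it equals $J_\lambda$. Theorem \ref{thm:los}(b) gives $(J_\lambda)_\dagger=\mathcal I$. Thus $A_\lambda$ is finite-dimensional and semisimple, with one $Q$-orbit of simple modules. Theorem \ref{thm:los}(c) says when this happens.
\end{proof}

\subsection{Positive-energy modules}

Let $E$ be a $\Zhu(\WB)$-module placed in a single degree. By Theorem \ref{thm:red}, the module $\mathcal L(E)$ of \eqref{eq:LE} is generated by $E$ and has no other singular vectors. These two properties characterise it as the quotient of $H(\Ind\Sk E)$ by its largest submodule not meeting $E$.

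\begin{theorem}\label{thm:equiv}
Every positive-energy $\WB$-module $Y$ satisfies
\[
Y=\Sing(Y)\oplus Y^{\cre}\qquad\text{and}\qquad Y\cong\bigoplus_r\mathcal L\bigl(\Sing(Y)_r\bigr).
\]
Hence $\Sing$ is an equivalence from the positive-energy $\WB$-modules to the graded $\Zhu(\WB)$-modules that have finitely many nonzero pieces below each degree.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:zhu}, the singular vectors of degree $r$ in any subquotient of $Y$ form a finite direct sum of modules with central characters $\chi_\mu$, where $\mu$ is allowed and $\mu(D_y)=-r$.

Suppose that $v\in\Sing(Y)_r\cap Y^{\cre}$ is nonzero. Then $v$ lies in the submodule generated by the $Y_j$ with $j<r$. Build up this submodule by adding the $Y_j$ in increasing order, one central character at a time. We obtain a finite filtration, each of whose quotients is generated by singular vectors of one degree $j<r$ and one central character $\chi_\lambda$, with $\lambda$ allowed and $\lambda(D_y)=-j$. The vector $v$ has a nonzero image in one of these quotients. That quotient then has singular vectors of degree $r$ and central character $\chi_\mu$, with $\mu$ allowed. By Theorem \ref{thm:link}, $\mu\in\Lambda(\lambda)$. Lemma \ref{lem:dom} gives $j=r$, a contradiction. Therefore
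\begin{equation}\label{eq:cap}
\Sing(Y)\cap Y^{\cre}=0.
\end{equation}

Next, give $Y'=\bigoplus_rY_r^*$ the contragredient action \cite[Sec.~5.2]{FHL}. As the conformal weights lie in $\frac12\ZZ$, the factor $(-z^{-2})^{L_0}$ in its definition is read as $e^{\pi\mathrm iL_0}z^{-2L_0}$. Then $Y'$ is a positive-energy $\WB$-module for $-s$ in place of $s$. Its creation and annihilation modes are the transposes of the annihilation and creation modes of $Y$, respectively. Hence $\Sing(Y')=(Y^{\cre})^\perp$. By (Z1), each $\Sing(Y)_r$ is the common kernel of finitely many modes, so we also have $(Y')^{\cre}=\Sing(Y)^\perp$. Since \eqref{eq:cap} was proved for every $s$, it applies to $Y'$. This gives $\Sing(Y)+Y^{\cre}=Y$.

Induction on the degree now shows that $\Sing(Y)$ generates $Y$. By \eqref{eq:cap}, the submodule generated by $\Sing(Y)_r$ has no singular vectors in other degrees, so it is isomorphic to $\mathcal L(\Sing(Y)_r)$. The sum of these submodules is direct, because a nonzero kernel of the sum map would contain a singular vector. Finally, $\mathcal L$ is a functor with $\Sing\mathcal L(E)=E$, and a morphism is determined by its restriction to the singular vectors. So $\Sing$ is an equivalence.
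\end{proof}

Take $s=0$ and $Y=\WB$. This module is generated by the vacuum, so it has no singular vectors of positive degree. It therefore has no nonzero proper ideal, and $\WB=\WS$. This completes the proofs of Main Theorems \ref{m1} and \ref{m2}.

\begin{corollary}\label{cor:nolog}
$L_0-s_0$ acts semisimply on every positive-energy $\WS$-module.
\end{corollary}

\begin{proof}
This operator is central in $U(\m,f)$, so it comes from $Z(\m)$ and acts on each $A_\lambda$-module as a scalar. The module is generated by its singular vectors.
\end{proof}

\subsection{Category $\cO$}

\begin{definition}
$\cO_s$ is the category of $\WS$-modules that are direct sums of finite-dimensional generalised eigenspaces of $L_0-s_0$, with finitely many eigenvalues having real part below any given bound.
\end{definition}

\noindent The following cases are included.
\begin{itemize}
\item $\cO_0$ contains the ordinary modules.
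\item Let $h\in\ft$ be real and generic. Call a mode of a generator \emph{raising} if it lowers $L_0$, or preserves $L_0$ and raises $h_0$. For $s=\varepsilon h$ with $\varepsilon>0$ small, these are exactly the annihilation modes of the generators. So $\cO_s$ contains the Bernstein--Gelfand--Gelfand category $\cO$ defined by $h$, whose objects have finite-dimensional weight spaces and weights in finitely many downward cones.
\item Spectral flow \cite{Li} turns modules twisted by an element of $\exp(2\pi\mathrm i\ft_\RR)$ into untwisted ones, at the cost of shifting $s$. The Ramond twist has this form. Indeed, $f$ is distinguished, hence even, in the Levi subalgebra centralising $\ft$. So $s$ can be chosen such that $x+s$ has integer eigenvalues on $\g$.
\end{itemize}

\begin{theorem}\label{thm:rational}
For every $s$, each module in $\cO_s$ is a direct sum of simple modules. The simple objects are the $\mathcal L(E)$, where $E$ runs over the simple modules of the finite-dimensional algebras $A_\lambda$. In particular, there are finitely many.
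\end{theorem}

\begin{proof}
Grade $Y\in\cO_s$ by the real parts of the eigenvalues of $L_0-s_0$. Then $Y$ is a positive-energy module, all of its submodules are graded, and each $\Sing(Y)_r$ is finite-dimensional. By Corollary \ref{cor:zhu}, $\Sing(Y)_r$ is a direct sum of simple modules of the finite-dimensional $A_\lambda$. Theorem \ref{thm:equiv} then decomposes $Y$ into the corresponding simple modules $\mathcal L(E)$. Conversely, these modules lie in $\cO_s$ by (Z3).
\end{proof}

\section{Examples}\label{sec:ex}

\subsection*{Example: the Bershadsky--Polyakov algebras}

Take $\g=\mathfrak{sl}_3$, $f$ minimal and $k$ admissible but not an integer. For $s=0$, we have $\m\cong\mathfrak{gl}_2$ and $U(\m,f)=Z(\m)$. Each nonzero $A_\lambda$ is thus $\CC$, and all untwisted positive-energy modules are completely reducible. In the Ramond sector, $\m\cong\mathfrak{sl}_3$ and the Zhu algebra can have nonsemisimple modules. Applying the equivalence $\mathcal L$ to the nonsplit sequences of top spaces found in \cite{FKR} returns the nonsplit sequences of their Main Theorem~4. Corollary \ref{cor:nolog} shows that no positive-energy module of these algebras is staggered.

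\subsection*{Example: exceptional W-algebras}

If $f\in\mathbb{O}_k$, then $\WS$ is $C_2$-cofinite \cite{Ara15a} and its Zhu algebra is finite-dimensional. This algebra is semisimple by Corollary \ref{cor:zhu}, so $\WS$ is rational by Theorem \ref{thm:equiv}. This is the theorem of \cite{McR}.

\subsection*{Example: subregular W-algebras of type $E$}

Let $\g$ be of type $E_6$, $E_7$ or $E_8$, with Coxeter number $h$, and let $f$ be subregular. Take $k=-h+p/q$ with $p,q\ge h$ coprime. Then $\mathbb{O}_k$ is the principal orbit, so $\WS$ is not $C_2$-cofinite. The element $f$ is distinguished but not principal, so it is not of standard Levi type. Here $\ft=0$, $\m\cong\g$ and $Q$ is trivial.

By \cite{Jos}, the codimension of the associated variety of $J_\lambda$ in the nilpotent cone is the number of roots of $\m$ that are integral for $\lambda$. The subregular orbit is the only one of codimension two. Theorem \ref{thm:rational} therefore says that the ordinary $\WS$-modules are completely reducible. The simple ones are in bijection with the central characters of the allowed weights for which exactly one positive root of $\m$ is integral.

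\appendix

\section{Proof of Theorem \ref{thm:detect}}\label{app}

Let $N=\Sk(E)$. It remains to prove that
\begin{equation}\label{eq:goal}
o(F)N\ne0\quad\Longrightarrow\quad\text{some zero mode of $H(\sI)$ acts nontrivially on $E$.}
\end{equation}
As in \cite[App.~A]{FKR}, we use the singular vector and a minimality argument to produce a closed element that cannot be exact. That proof relies on explicit formulae for the generators of the W-algebra. We use instead the fact that every vector in $F$ can be corrected to a cocycle.

\subsection{Closed lifts}

Let $\VV(F)$ be the Weyl module with top space $F$. It maps onto $\sI$, from which it inherits its conformal and $\ft$-weights. Let $R$ be the $\sC^-$-submodule of $\VV(F)\otimes\sG$ generated by $F$. Ordered monomials in the modes $u_{(-n)}$, $n\ge1$, of the standard generators, applied to a basis of $F$, form a basis of $R$. For $v\in F$, \eqref{eq:d} gives
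\begin{equation}\label{eq:dv}
dv=\sum_{\alpha(x)>0}c^\alpha_{(-1)}(e_\alpha v),
\end{equation}
so $R$ is a subcomplex. Let $R'\subset R$ be the span of the basis elements whose monomial is nonempty. It contains everything of positive ghost number, so it is also a subcomplex and contains $dF$.

\begin{lemma}\label{lem:lift}
For each homogeneous $v\in F$, there is $v'\in R'$, of ghost number $0$ and with the same weights as $v$, such that $v-v'$ is closed.
\end{lemma}

\begin{proof}
It suffices to show that $H^1(R')=0$. Filter $R$ by field weight, counting the conformal weight of the vector in $F$ as well. The modes $u_{(n)}$ with $n\ge0$ act as zero on $\gr R$, so $\gr R=\gr\sC^-\otimes F$, where $\gr\sC^-$ is free supercommutative. Now filter further by the conformal weight of the factor in $F$. This removes the terms \eqref{eq:dv}, and the differential becomes $d\otimes1$.

The adapted generators and their derivatives generate $\gr\sC^-$ freely, and $d$ acts linearly on them. So the cohomology of $\gr\sC^-$ is concentrated in ghost number $0$. The subcomplex $R'$ corresponds to the part of $\gr\sC^-$ of positive conformal weight. Both filtrations are finite in each conformal weight, and therefore $H^1(R')=0$.
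\end{proof}

\subsection{The proof}

We map $R$ into $\sI\otimes\sG$ and regard its elements as fields. Their zero modes act on $\cC_0(N)$, the lowest piece of $\cC(\Ind N)$.

\begin{lemma}\label{lem:tri}
Suppose that $v'\in R'$ has conformal weight $\Delta$ and has a zero mode. Then $o(v')$ acts on $\cC_0(N)$ as a sum of operators $T\,o(w)$, where $T$ is a product of zero modes of standard generators and $w\in F$ has conformal weight less than $\Delta$.
\end{lemma}

\begin{proof}
The field $v'$ is a sum of normally ordered products of one field from $F$ with derivatives of at least one standard generator. So $o(v')$ is a locally finite sum of products of modes, each having field weight at most $\Delta$ and containing exactly one mode from $F$.

Reorder each product so that creation modes are on the left, annihilation modes are on the right, and the mode from $F$ comes last among the zero modes. By \eqref{eq:prim} and the linearity of the operator product expansions of $\sC^-$, every commutator keeps exactly one mode from $F$ and lowers the field weight. Only products of zero modes act nontrivially on the lowest piece, so the surviving terms have the form $T\,o(w)$. In each of them, either $T$ is nonempty or a commutator was taken. As the standard generators have positive conformal weights, $w$ has conformal weight less than $\Delta$ in both cases.
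\end{proof}

Now assume that $o(F)N\ne0$. The space $o(F)$ is $\operatorname{ad}\m$-stable and $\Wh(N)$ generates $N$, so $o(F)\Wh(N)\ne0$. Let $Z\subseteq\Hom(\mathcal S,N)$ be the space of cocycles of ghost number $0$ in $\cC_0(N)$. Evaluation at $1$ identifies $Z$ with $\Wh(N)=E$ and commutes with $o(F)$. Hence $o(F)Z\ne0$.

Choose a homogeneous $v\in F$ of \emph{minimal} conformal weight such that $o(v)z\ne0$ for some $z\in Z$. Let $v'$ be as in Lemma \ref{lem:lift}. By Lemma \ref{lem:tri} and minimality, $o(v')z=0$. Therefore
\[
o(v-v')z=o(v)z\ne0.
\]
The left-hand side is a cocycle of ghost number $0$. It is not exact, because $\cC_0(N)$ has nothing in negative ghost number. The class of $v-v'$ thus lies in $H(\sI)$ and its zero mode acts nontrivially on $E$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:detect}. \qed

\end{document}
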